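\documentclass{amsart}
\usepackage{amssymb}

\title[Implied existence of link types]{Ribbon concordance and implied existence of link types for Reeb flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\CZ}{\mathrm{CZ}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
A link of closed Reeb orbits in a $3$-manifold can force closed orbits in prescribed homotopy classes of its complement. We show that it can force link types. Suppose the binding of a supporting open book with pseudo-Anosov monodromy is closed for a Reeb flow, which may be degenerate and need not be transverse to the pages. Then every link of periodic orbits of the monodromy is realized by closed Reeb orbits up to ribbon concordance. It is realized up to isotopy unless the flow has an orbit of Conley-Zehnder index one that is contractible in the complement of the binding. With that exception, the figure eight binding forces every knot and link. Similar statements hold for the links of an Anosov Reeb flow.
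\end{abstract}

\maketitle

\section{Introduction}

Let $\xi$ be a co-oriented contact structure on a closed connected $3$-manifold $V$, and let $L$ be a link of closed orbits of a Reeb flow for $\xi$. Momin \cite{Momin} showed that the presence of $L$ can imply the existence of further closed orbits in prescribed free homotopy classes of $V\setminus L$. Homotopy classes do not tell us how these orbits are knotted, or how they link one another. This article is about the finer problem:

\begin{quote}
\textbf{Question:} Which knot and link types must occur among the closed orbits of a Reeb flow for which $L$ is closed?
\end{quote}

For suspensions of surface maps the answer is the basis of Nielsen-Thurston forcing theory: each finite union of periodic orbits of a pseudo-Anosov map is present, with the same braid type, in every isotopic map \cite{AF,Hall,Boyland}. The proof follows periodic orbits along an isotopy, and the surface of section keeps their periods bounded. In a family of Reeb flows there is no such bound. We will see that the conclusion survives all the same. It always holds up to ribbon concordance, and it holds up to isotopy in the absence of one specific kind of closed orbit.

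\subsection{The hypotheses}

Throughout, $L$ is a transverse link in $(V,\xi)$, possibly empty, with exterior $M$. We assume:
\begin{quote}
$(A)$ \ $M$ is irreducible and aspherical, and $\partial M$ is incompressible.
\end{quote}
This holds, for example, if $V\setminus L$ is hyperbolic. Let $\F(L)$ be the set of positive contact forms for $\xi$ whose Reeb vector field $X_\lambda$ is tangent to $L$. Links in $V\setminus L$ are ordered and oriented, and their isotopies take place in $V\setminus L$.

\begin{definition}
A link $\Gamma=(\gamma_1,\dots,\gamma_n)$ in $V\setminus L$ is \emph{proper} if the free homotopy classes $a_i=[\gamma_i]$ are pairwise distinct, primitive (non-trivial and not proper powers), and not represented by loops in $\partial M$.
\end{definition}

A \emph{realization} of $\Gamma$ by a contact form is a tuple $x=(x_1,\dots,x_n)$ of simple closed orbits that is isotopic to $\Gamma$. If the orbits are non-degenerate, with linearized return maps $P_i$, the \emph{sign} of the tuple is
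\[
\epsilon(x)=\prod_i \mathrm{sign}\det(I-P_i).
\]

\begin{definition}\label{def-essential}
A \emph{model} is a non-degenerate form $\lambda_0\in\F(L)$ with no closed orbit that lies in $V\setminus L$ and is contractible there. A proper link $\Gamma$ is \emph{essential} for $\lambda_0$ if one of the following holds.
\begin{itemize}
\item[(a)] $\Gamma$ has finitely many realizations, and the sum of their signs is non-zero.
\item[(b)] $\Gamma$ has a realization, and all its realizations have the same sign.
\end{itemize}
We let $S$ be the set of all realizations in case (a), and a set consisting of one realization in case (b).
\end{definition}

The conclusions will be expressed using a relation introduced by Gordon \cite{Gordon}.

\begin{definition}
We write $\Gamma_+\geq\Gamma_-$ if there is a \emph{ribbon concordance} from $\Gamma_+$ to $\Gamma_-$. This is a union of disjoint embedded annuli in $[0,1]\times(V\setminus L)$, joining the components of $\{1\}\times\Gamma_+$ to those of $\{0\}\times\Gamma_-$, on which the $[0,1]$-coordinate is a Morse function with no interior local maximum.
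\end{definition}

Finally we name the orbits that stand between concordance and isotopy. If a closed orbit $z$ is contractible in $V\setminus L$, we compute its Conley-Zehnder index and its self-linking number with a capping disc in $V\setminus L$. By $(A)$ the choice of disc is irrelevant. For degenerate orbits we use the lower and upper semicontinuous extensions $\CZ_\pm$ of the index.

\begin{definition}
An \emph{index one orbit} is a closed orbit $z$ in $V\setminus L$, possibly multiply covered, that is contractible in $V\setminus L$ and satisfies $\CZ_-(z)\leq1\leq\CZ_+(z)$.
\end{definition}

\subsection{A general implied existence result for link types}

We write $T(z)$ for the period of a closed orbit $z$.

\begin{theorem}\label{thm-main}
Let $\Gamma$ be essential for a model $\lambda_0$, and let $\lambda\in\F(L)$ be arbitrary.
\begin{enumerate}
\item There is a link $\Gamma'=(\gamma'_1,\dots,\gamma_n')$ of simple closed orbits of $\lambda$ with $\Gamma'\geq\Gamma$.
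\item If $\lambda$ has no index one orbit, then $\Gamma'$ can be chosen isotopic to $\Gamma$.
\item If $\lambda$ is non-degenerate, then in (2) it is enough to exclude those index one orbits that are simple, have self-linking number $-1$, and bound a ribbon disc in $[0,1]\times(V\setminus L)$.
\end{enumerate}
In each case $T(\gamma_i')\leq C\max_{x\in S}T(x_i)$, where $C$ depends only on $\max|\log(\lambda/\lambda_0)|$.
\end{theorem}

Part (1) fixes all concordance invariants of $\Gamma'$, such as its linking numbers, Milnor invariants and slice genera. The hypothesis of part (2) holds if all contractible orbits have $\CZ_-\geq2$. In particular it holds on strictly convex energy levels in $\R^4$ \cite{HWZconvex}. It also holds whenever no closed orbit is contractible in $V\setminus L$.

\subsection{Some applications}

Call a pair $(\lambda_0,L)$, with $L\neq\emptyset$ and $\lambda_0\in\F(L)$, \emph{fibered} if there is a fibration $\pi:V\setminus L\to\R/\Z$ with connected fibers such that
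\begin{itemize}
\item $\inf d\pi(X_{\lambda_0})>0$;
\item each component of $L$ has a tubular neighborhood $S^1\times D^2$, with angles $t,\phi\in\R/\Z$ on the two factors, in which $\pi=pt+q\phi$ for some integers $p,q$.
\end{itemize}
The binding of an open book, with its Thurston-Winkelnkemper form, is an example. So is the union of the binding with finitely many closed orbits of that form.

\begin{corollary}\label{cor-fibered}
Let $(\lambda_0,L)$ be fibered, with monodromy isotopic to a pseudo-Anosov map $\psi$. Let $\Gamma\subset V\setminus L$ be any link of closed orbits of the suspension of $\psi$. Then every $\lambda\in\F(L)$ has a link of closed orbits $\Gamma'\geq\Gamma$. If $\lambda$ has no index one orbit, it has a link of closed orbits isotopic to $\Gamma$. In both cases $T(\gamma_i')\leq C\deg(\pi|_{\gamma_i})$, with $C$ independent of $\Gamma$.
\end{corollary}

This covers the tight fibered hyperbolic knots of \cite{Momin}, such as the pretzel knot $(-2,3,7)$. In the example worked out in \cite[\S6]{Momin}, a single closed orbit forces everything.

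\begin{corollary}\label{cor-eight}
Let $\xi$ be the contact structure on $S^3$ supported by the open book of the figure eight knot. Suppose a Reeb flow for $\xi$ has a closed orbit $L$ transversely isotopic to the binding.
\begin{enumerate}
\item Every concordance class of links in $S^3$ contains a link of closed orbits.
\item If the flow has no index one orbit, then every knot and link in $S^3$ is isotopic to a link of closed orbits.
\end{enumerate}
\end{corollary}

The theorem also has content when $L$ is empty.

\begin{corollary}\label{cor-anosov}
Suppose $\xi$ has an Anosov Reeb flow. Let $\Gamma$ be a link of closed orbits of this flow in distinct primitive homotopy classes. Then every Reeb flow for $\xi$ has a link of closed orbits $\Gamma'\geq\Gamma$, and every Reeb flow for $\xi$ without index one orbits realizes $\Gamma$.
\end{corollary}

For the geodesic flow of a closed oriented hyperbolic surface, every link of closed orbits satisfies the condition on homotopy classes.

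\subsection{Further comments and outline}

\subsubsection{Comments}
Contact homology in orbit complements has been used to force homotopy classes and topological entropy; see \cite{Momin,HMS,AP}, and \cite{Zung} for a related result on pseudo-Anosov flows. Forcing of knot types has been available where there is extra structure. For geodesic flows on surfaces, curve shortening controls flat knot types \cite{Angenent,AMaz}. For Hamiltonian maps of surfaces, disjoint Floer cylinders are braid isotopies. This gives braid Floer homology \cite{BGVW} and braid stability \cite{AMei,HutBraid}. For Reeb flows, a neck stretching argument in \cite{ADMP} produces a new link of orbits after a $C^0$-small perturbation, without determining its type. Reeb flows containing all links were constructed in \cite{EG}; in Corollary \ref{cor-eight} this property is forced.

An embedded holomorphic cylinder in a symplectization is not an isotopy, because its level sets can change. By the maximum principle it is a ribbon concordance, as is familiar for complex curves (see \cite{Hayden}). Our method is to pass from the model to $\lambda$ and back, so as to obtain $\Gamma\geq\Gamma'\geq\Gamma$. We then apply Agol's proof \cite{Agol} that ribbon concordance is a partial order.

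We do not know whether the hypothesis in part (2) can be removed. When index one orbits break off, our curves only exhibit $\Gamma$ as a band sum of $\Gamma'$ with further components, and the inequality $\Gamma\geq\Gamma'$ is lost.

\subsubsection{Outline}
Section 2 fixes the set-up. Section 3 shows that closed chains of holomorphic cylinders preserve link types. Section 4 produces such chains by a trace argument. Section 5 stretches the neck and treats degenerate forms. Section 6 proves the corollaries.

\section{Review of the geometric and analytic set-up}

Fix a model $\lambda_0$ and an essential link $\Gamma$ with classes $a_1,\dots,a_n$. A closed orbit in a class $a_i$ is automatically simple. Orbits in different classes $a_i$ are therefore disjoint.

\subsection{Almost-complex structures}

Let $s$ be the first coordinate on $\R\times V$, and put $Z=\R\times L$. A contact form $\lambda$ and a compatible complex structure $j$ on $\xi$ determine a cylindrical almost-complex structure, by $J\partial_s=X_\lambda$ and $J|_\xi=j$. If $\lambda$ is non-degenerate and $j$ is generic, all somewhere injective curves are regular, and those other than trivial cylinders have index at least $1$ \cite{Dragnev}. Fix such a structure $J_0$ for $\lambda_0$.

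Call an almost-complex structure $J$ \emph{pseudoconvex} if $-d(ds\circ J)$ is positive on the complex line $\ker ds\cap J\ker ds$ at every point. This is a $C^1$-open condition on compact sets. On a holomorphic curve the form $-d(ds\circ J)$ restricts to the Laplacian of $s$. Hence, for pseudoconvex $J$,
\begin{equation}\label{eq-max}
\Delta s>0\ \text{ at every critical point of $s$ on an embedded $J$-holomorphic curve.}
\end{equation}

\begin{definition}
$J$ is \emph{admissible} if
\begin{itemize}
\item $J$ is pseudoconvex, $Z$ is $J$-holomorphic, and $J=J_0$ for $|s|$ large;
\item $J$ is compatible with $d(e^g\lambda_0)$, for a function $g$ on $\R\times V$ with $\partial_sg>0$ everywhere and $g=s$ for $|s|$ large.
\end{itemize}
A path of admissible structures is understood to come with a path of functions $g$.
\end{definition}

\begin{lemma}\label{lem-J}
Let $\lambda=e^f\lambda_0\in\F(L)$. Let $\beta:\R\to[0,1]$ satisfy $|\beta'|\max|f|<1$, and put $\lambda^s=e^{\beta(s)f}\lambda_0$. Given compatible complex structures $j_s$ on $\xi$, define $J$ by $J\partial_s=X_{\lambda^s}$ and $J|_\xi=j_s$. Then $J$ is pseudoconvex and compatible with $d(e^s\lambda^s)$, and $Z$ is $J$-holomorphic.
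\end{lemma}

\begin{proof}
We have $-ds\circ J=\lambda^s$, which gives pseudoconvexity. Compatibility follows from
\[
d(e^s\lambda^s)=e^s\big((1+\beta'f)\,ds\wedge\lambda^s+d_V\lambda^s\big).
\]
The Reeb fields of $\lambda_0$ and $e^h\lambda_0$ are parallel exactly where $dh|_\xi=0$. So $df|_\xi$ vanishes along $L$, and every $\lambda^s$ lies in $\F(L)$.
\end{proof}

\subsection{The contact complex of the model}\label{sec-complex}

By a \emph{cylinder} we mean a finite energy holomorphic cylinder disjoint from $Z$, with one positive and one negative end, both in one of the classes $a_i$. Cylinders are somewhere injective, since their ends are simple. After a choice of reference surfaces, each cylinder between orbits of $\lambda_0$ has a class in $H_2(V;\Z)$. This class is additive under concatenation. For a cylinder from an orbit to itself it is the class of the resulting torus.

Let $C_i$ be the free $\Q[H_2(V;\Z)]$-module on the closed orbits of $\lambda_0$ in the class $a_i$. Call an admissible $J$ \emph{regular} if all its cylinders are regular. The triples $(\lambda_0,L,a_i)$ satisfy condition $(PLC)$ of \cite{Momin}. The map $(s,p)\mapsto(g(s,p),p)$ carries admissible structures into the class used there, and the generic perturbations made there preserve pseudoconvexity if they are small. So \cite[\S4]{Momin} provides the following.

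\begin{itemize}
\item[(F1)] There is a map $\partial_i:C_i\to C_i$ that counts $J_0$-cylinders of index $1$. It decreases periods.
\item[(F2)] For regular $J$ there is a map $\Phi_i(J):C_i\to C_i$ that counts $J$-cylinders of index $0$. The map $\Phi_i(J_0)$ is the identity.
\item[(F3)] Along a generic path $J_\tau$ of admissible structures, regular parameters are dense. There are finitely many cylinders of index $-1$ with positive end below any given period. If $\tau_-<\tau_+$ are regular, then
\[
\Phi_i(J_{\tau_+})-\Phi_i(J_{\tau_-})=\partial_iK_i+K_i\partial_i,
\]
where $K_i$ counts the cylinders of index $-1$ with $\tau_-<\tau<\tau_+$.
\end{itemize}
The two ends of a cylinder of odd index have opposite values of $\mathrm{sign}\det(I-P)$.

\subsection{Some facts about indices and intersections}

Consider a curve $u$ of genus zero with one positive end $z$ and negative ends $z_1,\dots,z_k$, all non-degenerate. In a trivialization of $\xi$ along $u$,
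\[
\Ind(u)=\CZ(z)-\sum_l\CZ(z_l)+k-1.
\]
If $u$ lies in a symplectization and does not cover a trivial cylinder, then by \cite{HWZII}
\begin{equation}\label{eq-wind}
\lfloor\CZ(z)/2\rfloor-\sum_l\lceil\CZ(z_l)/2\rceil\geq1-k.
\end{equation}
The iteration formulas in dimension three \cite[\S2.2]{Momin} have the following consequence.
\begin{itemize}
\item[(I)] If some iterate of a non-degenerate orbit $e$ has index at least $1$, then $\CZ(e^m)$ is at least $1$ for all $m\geq 1$ and is non-decreasing in $m$.
\end{itemize}

Fix trivializations of $\xi$ over the simple orbits. For a somewhere injective curve $u$, possibly disconnected, the relative adjunction formula \cite{HutIndex} reads
\begin{equation}\label{eq-adj}
c(u)=\chi(u)+Q(u)+w_+(u)-w_-(u)-2\delta(u).
\end{equation}
The relative Chern number $c$ and the relative self-intersection $Q(u)=Q(u,u)$ depend only on the relative homology class. Both are additive under concatenation, and $Q(\cdot,\cdot)$ is bilinear. The number $\delta(u)\geq0$ vanishes exactly when $u$ is embedded. The terms $w_\pm$ are the total writhes of the braids at the positive and negative ends. An orbit covered with total multiplicity one contributes nothing to them. For distinct irreducible curves, $Q(u,u')$ is their intersection number, minus the linking of their positive ends, plus the linking of their negative ends.

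We will use one special case of the winding bounds in \cite{HutIndex}:
\begin{itemize}
\item[(W)] If all the ends at covers of a simple orbit have $\CZ=1$, then their writhes and linking numbers are at most $0$ for positive ends and at least $0$ for negative ends.
\end{itemize}

\section{Ribbon concordance, intersections and compactness}

\subsection{Ribbon concordances in both directions}

The next statement is Agol's theorem \cite{Agol} for links in $M$. We need an isotopy inside $M$, so we give the proof. Step 1 is due to Gordon \cite{Gordon} and Step 2 to Agol.

\begin{proposition}\label{prop-ribbon}
If $\Gamma_1$ is a proper link and $\Gamma_1\geq\Gamma_2\geq\Gamma_1$, then $\Gamma_1$ and $\Gamma_2$ are isotopic.
\end{proposition}

\begin{proof}
All components of both links have infinite order in $\pi_1M$. By $(A)$, their exteriors $E_1,E_2\subset M$ are irreducible with incompressible boundary. So the exteriors are Haken and aspherical, and their groups are residually finite \cite{Hempel}.

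\emph{Step 1.} Let $Y\subset[0,1]\times M$ be the exterior of a ribbon concordance between proper links, with top $E_+$ and bottom $E_-$. It is built from $E_-$ by attaching a $1$-handle for each minimum and a $2$-handle for each saddle. Dually, it is built from $E_+$ with handles of index $2$ and $3$. Hence $\pi_1E_+\to\pi_1Y$ is onto.

By Mayer-Vietoris, $H_*(Y,E_-)=0$. So $\pi_1Y$ is obtained from $\pi_1E_-$ by adding equally many generators and relations, with an invertible matrix of exponent sums. Such a system of equations has a solution in any compact connected Lie group \cite{GR}. Thus every homomorphism $\pi_1E_-\to U(N)$ extends to $\pi_1Y$. By residual finiteness, $\pi_1E_-\to\pi_1Y$ is injective.

\emph{Step 2.} Now let $Y$ be the exterior of the composite concordance from $\Gamma_1$ to itself. Put
\[
B=\Hom(\pi_1E_1,U(N)),\qquad B'=\Hom(\pi_1Y,U(N)).
\]
By Step 1, the top end makes $B'$ a real algebraic subset of $B$, and the bottom end gives a polynomial surjection $B'\to B$. Let $d_k$ denote the number of irreducible components of dimension at least $k$. The surjection gives $d_k(B')\geq d_k(B)$ for every $k$.

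Suppose $B'\neq B$, and let $k$ be the largest dimension of a component of $B$ not contained in $B'$. Then each component of $B'$ of dimension at least $k$ is a component of $B$. So $d_k(B')<d_k(B)$, a contradiction. Hence $B'=B$ for every $N$. By residual finiteness, the map $\pi_1E_1\to\pi_1Y$ from the top end is injective.

Let $W\subset Y$ be the exterior of the upper concordance, from $\Gamma_1$ to $\Gamma_2$. It follows that $\pi_1E_1\to\pi_1W$ is an isomorphism. By Step 1, $\pi_1E_2\to\pi_1W$ is injective.

\emph{Step 3.} The lateral boundary of $W$ is a product $[0,1]\times\partial E_1$. We take the given product structure on $[0,1]\times\partial M$, and one that preserves meridians along the annuli. Since $E_1$ is aspherical, the projection of the lateral boundary to $\partial E_1$ extends to a retraction $r:W\to E_1$.

The map $r|_{E_2}$ is injective on $\pi_1$ and restricts to a homeomorphism of the boundaries. By \cite[Theorem 6.1]{Wald} it is homotopic, relative to the boundary, to a homeomorphism. This homeomorphism preserves meridians. It therefore extends to a homeomorphism $h$ of $M$ that fixes $\partial M$ and sends $\Gamma_2$ to $\Gamma_1$, respecting order and orientations.

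The retraction $r$ and the projection $W\to M$ agree on $E_1\cup([0,1]\times\partial M)$. This set is connected and carries $\pi_1W$. As $M$ is aspherical, the two maps into $M$ are homotopic relative to it. So $h|_{E_2}$ is homotopic to the inclusion relative to $\partial M$. The homotopy extends over $M$, which is obtained from $E_2$ by attaching $2$-cells and $3$-cells. Thus $h$ is homotopic to the identity relative to $\partial M$.

It follows that $h$ is isotopic to the identity. For $L\neq\emptyset$ this is \cite[Theorem 7.1]{Wald}. For closed aspherical manifolds it follows from geometrization and \cite{Wald,Scott,BO,GMT}.
\end{proof}

\subsection{Closed chains of cylinders}

A \emph{tuple} is a link $x=(x_1,\dots,x_n)$ of closed orbits of $\lambda_0$ with $[x_i]=a_i$. A \emph{step} from $x$ to $y$ consists of one admissible $J$, possibly $J_0$, and a $J$-cylinder from $x_i$ to $y_i$ for each $i$. Its class is the sum of the classes of these cylinders. A \emph{closed chain} is a finite sequence of consecutive steps that ends where it begins and has total class zero.

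\begin{lemma}\label{lem-chain}
In a closed chain, the cylinders of each step are embedded and pairwise disjoint. All tuples in the chain are isotopic.
\end{lemma}

\begin{proof}
Let $u$ be the union of the cylinders in one step. Its positive ends are at distinct simple orbits, and so are its negative ends. So \eqref{eq-adj} becomes $2\delta(u)=Q(u)-c(u)$. Sum this over the chain. The right side gives the value of $Q-c$ on the class of the trivial cylinders, which is zero. Hence $\delta(u)=0$ for every step.

Truncate a step at levels $\pm s_0$, with $s_0$ so large that the slices are transverse and isotopic to the limiting tuples. Perturb the surface slightly in $C^2$ so that $s$ is Morse on it. By \eqref{eq-max}, the Hessian of $s$ still has positive trace at each critical point. So every step gives a ribbon concordance. Any two tuples $x,y$ of the chain then satisfy $x\geq y\geq x$, and Proposition \ref{prop-ribbon} applies.
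\end{proof}

\subsection{Compactness}

The following is contained in \cite[\S3.2]{Momin}. We recall the reason for it.

\begin{lemma}\label{lem-compact}
Suppose cylinders $u^k$ converge to a holomorphic building in the sense of \cite{BEHWZ}, possibly while a neck is stretched, and that $Z$ is holomorphic throughout. Then no asymptotic orbit of the building lies in $L$, and no component meets $Z$.
\end{lemma}

\begin{proof}
An asymptotic orbit in $L$ would give embedded circles in the domains of the $u^k$ whose images converge to a cover of a component of $L$. These images are homotopic to non-trivial loops in $\partial M$. But a circle in a cylinder either bounds a disc or is parallel to the ends. The first case contradicts incompressibility, and the second contradicts properness of $\Gamma$.

So no component lies in $Z$. An intersection with $Z$ would then be isolated and positive, and would persist for $u^k$.
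\end{proof}

If no neck is stretched, the limit is a broken cylinder, because $\lambda_0$ has no orbit contractible in $V\setminus L$.

\section{A trace for each link type}

\begin{proposition}\label{prop-trace}
Let $J$ be regular and joined to $J_0$ by a path of admissible structures. Then for some $x\in S$ there is a $J$-step from $x$ to $x$ of class zero whose cylinders all have index $0$.
\end{proposition}

\begin{proof}
Write $[\,\cdot\,]_0$ for the coefficient of $0\in H_2(V;\Z)$ in an element of the group ring. For regular $J$ define
\[
t(J)=\sum_{x\in S}\epsilon(x)\Big[\prod_{i=1}^n\langle\Phi_i(J)x_i,x_i\rangle\Big]_0 .
\]
By (F2), $t(J_0)=\sum_{x\in S}\epsilon(x)\neq0$. It suffices to prove that $t$ is constant along a generic path $J_\tau$.

By (F1) and (F3), the coefficients that appear in $t(J_\tau)$ change at only finitely many parameters. Let $\sigma$ be one of them. Let $d_j^\pm(x_j)$ be the values of $\langle\Phi_j(J_\tau)x_j,x_j\rangle$ just after and just before $\sigma$. Letting $\tau\to\sigma$, we see that every class occurring in $d_j^\pm(x_j)$ is represented by a broken $J_\sigma$-cylinder from $x_j$ to itself.

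Let $K_i$ count the $J_\sigma$-cylinders of index $-1$. For tuples $x,y$ that agree outside the $i$th entry, one of which lies in $S$, put
\[
A_i(x,y)=\Big[\langle\partial_ix_i,y_i\rangle\,\langle K_iy_i,x_i\rangle\prod_{j<i}d_j^+(x_j)\prod_{j>i}d_j^-(x_j)\Big]_0 .
\]
Change the factors of the product in $t$ one at a time and use (F3). The jump of $t$ at $\sigma$ is the finite sum
\begin{equation}\label{eq-jump}
\sum_{i=1}^n\ \sum_{x\in S}\ \sum_y\ \epsilon(x)\big(A_i(x,y)+A_i(y,x)\big).
\end{equation}

Suppose $A_i(x,y)\neq0$. Then $\epsilon(y)=-\epsilon(x)$, and we claim that $x$ and $y$ lie on a closed chain. The first step goes from $x$ to $y$. It consists of a $J_0$-cylinder from $x_i$ to $y_i$ and the trivial cylinders over the other entries. To return, use the $J_\sigma$-cylinder from $y_i$ to $x_i$ and the broken $J_\sigma$-cylinders from $x_j$ to $x_j$ for $j\neq i$. Insert trivial cylinders so that their $J_\sigma$-levels belong to the same step. Since $A_i(x,y)$ is a coefficient of the zero class, all these cylinders can be chosen with total class zero. This proves the claim.

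By Lemma \ref{lem-chain}, $x$ and $y$ are isotopic, so they are realizations of $\Gamma$ with opposite signs. In case (b) of Definition \ref{def-essential} this cannot happen, and every term of \eqref{eq-jump} vanishes. In case (a) both tuples lie in $S$. Then $A_i(x,y)$ occurs in \eqref{eq-jump} twice, with coefficients $\epsilon(x)$ and $\epsilon(y)$, and cancels. In either case the jump is zero.
\end{proof}

\section{Stretching the neck, and forms with degeneracies}

\subsection{The limit buildings}

Suppose first that $\lambda=e^f\lambda_0\in\F(L)$ is non-degenerate. Put $\ell=2(1+\max|f|)$, and choose a generic cylindrical structure for $\lambda$. For $R>0$, apply Lemma \ref{lem-J} with a function $\beta$ that
\begin{itemize}
\item vanishes outside $[-\ell,R+\ell]$;
\item equals $1$ on the neck $[0,R]$;
\item has a shape independent of $R$ on the \emph{lower piece} $[-\ell,0]$ and the \emph{upper piece} $[R,R+\ell]$.
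\end{itemize}
Choose $j_s$ in the same way, so that $J$ is the chosen cylindrical structure on the neck and is $J_0$ outside $[-\ell,R+\ell]$. This $J$ is admissible. Scaling $\beta$ to zero and deforming $j_s$ joins it to $J_0$ through admissible structures.

Perturb $J$ slightly on the two pieces, independently of $R$ and keeping $Z$ holomorphic. We do this so that all somewhere injective curves disjoint from $Z$ in the two completed pieces are regular. Now take $R_k\to\infty$. A further perturbation on the upper piece, tending to zero with $k$, gives regular structures $J^k$.

By Proposition \ref{prop-trace}, after passing to a subsequence there are a tuple $x\in S$ and $J^k$-cylinders $u_i^k$ of index $0$ from $x_i$ to $x_i$, with total class zero. By Lemma \ref{lem-chain}, for each $k$ these cylinders are embedded and pairwise disjoint. Their energies are bounded by Stokes' theorem. By \cite{BEHWZ} we may assume that each sequence $u_i^k$ converges to a building, and Lemma \ref{lem-compact} applies to it.

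Each component of this building has genus zero and one positive end. The \emph{main} components are those on the path from the top orbit to the bottom orbit. The orbits between them lie in the class $a_i$. Each remaining negative end of a main component is the top of a \emph{branch}, that is, a sub-building with no free negative end. All orbits in a branch are contractible in $V\setminus L$, so they are orbits of $\lambda$. In particular, the level in the lower piece consists of a cylinder $v_i$ and some planes. Let $\gamma_i'$ be the positive end of $v_i$, and put $\Gamma'=(\gamma_1',\dots,\gamma_n')$.

\begin{lemma}\label{lem-branches}
Every orbit in a branch has $\CZ=1$. Every component in a symplectization level covers a trivial cylinder.
\end{lemma}

\begin{proof}
We first prove a claim about an orbit $z$ in a branch. We have $\CZ(z)\geq1$, and $\CZ(z)\geq2$ if some component below $z$ lies in a symplectization level and does not cover a trivial cylinder.

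Argue by induction from the bottom. The group $\pi_1M$ is torsion free, so the simple orbit underlying $z$ is contractible, and (I) applies in its disc trivialization. Let $u$ be the component directly below $z$, with negative ends $z_1,\dots,z_k$. There are three cases.
\begin{itemize}
\item If $u$ lies in the lower piece, it covers a somewhere injective plane. That plane has index at least $0$, so its end has $\CZ\geq1$. Now use (I).
\item If $u$ covers a trivial cylinder, then $k\geq1$ and (I) gives $\CZ(z)\geq\CZ(z_l)$ for all $l$.
\item Otherwise \eqref{eq-wind} gives $\lfloor\CZ(z)/2\rfloor\geq k+1-k=1$.
\end{itemize}
This proves the claim.

A branch with top $z$ has total index $\CZ(z)-1\geq0$. Each main component has a simple positive end, so it is somewhere injective and has index at least $0$. These indices add up to zero, so they all vanish. Hence the main components in symplectization levels are trivial cylinders, and the top of each branch has $\CZ=1$. The lemma follows from the claim and (I).
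\end{proof}

All branches are therefore attached to the component $u_i^+$ in the upper piece. Its positive end is $x_i$. Its negative ends are $\gamma_i'$ and the tops $z_1,\dots,z_p$ of the branches. Stokes' theorem gives
\begin{equation}\label{eq-period}
T(\gamma_i')+\sum_lT(z_l)\leq e^\ell\,T(x_i).
\end{equation}

\begin{lemma}\label{lem-slice}
If $p\geq1$, then $\lambda$ has a simple index one orbit with self-linking number $-1$ that bounds a ribbon disc.
\end{lemma}

\begin{proof}
Trivialize $\xi$ over the contractible orbits using capping discs. Trivialize it over $\gamma_i'$ and over the top and bottom copies of $x_i$ so that $c(u_i^+)=c(v_i)=0$. Then $c(u_i^k)=0$ for large $k$. Since $u_i^k$ is embedded, \eqref{eq-adj} gives $Q(u_i^k)=0$.

Write the level in the lower piece as a current $v_i+\sum_jm_jP_j$, with distinct somewhere injective planes $P_j$. By (I), their ends have $\CZ=1$. Additivity gives
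\[
Q(u_i^+)+Q\Big(v_i+\sum_jm_jP_j\Big)=0.
\]
Since $\chi(u_i^+)=-p$, \eqref{eq-adj} and (W) give $Q(u_i^+)\geq p>0$. So the second term is negative.

By \eqref{eq-adj}, (W) and positivity of intersections, the numbers $Q(v_i)$, $Q(v_i,P_j)$ and $Q(P_j,P_{j'})$ with $j\neq j'$ are non-negative. Hence some plane $P=P_j$ has $Q(P)<0$. But
\[
Q(P)=-1-w_+(P)+2\delta(P),\qquad w_+(P)\leq0.
\]
So $Q(P)=-1$ and $P$ is embedded. If the end of $P$ is the $m$-fold cover of a simple orbit $e$, then $Q(P)=m^2\,\mathrm{sl}(e)$. Thus $m=1$ and $\mathrm{sl}(e)=-1$. By \eqref{eq-max}, truncating and perturbing $P$ gives a ribbon disc for $e$.
\end{proof}

\subsection{The proof of Theorem \ref{thm-main}}

\begin{proof}
Assume first that $\lambda$ is non-degenerate, and keep the notation above. Choose $s_1>0$ so large that, in the completed lower piece,
\begin{itemize}
\item all the limit curves cross the level $\{s=s_1\}$ transversely, in one circle for each positive end;
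\item the slices of $v_1,\dots,v_n$ form a link isotopic to $\Gamma'$.
\end{itemize}
For large $k$, the slice of $u_i^k$ at this level consists of a circle $c_i$ that is $C^1$-close to the slice of $v_i$, and one further circle for each plane. So $(c_1,\dots,c_n)$ is isotopic to $\Gamma'$.

The circle $c_i$ is not contractible, so it cuts $u_i^k$ into two half-cylinders. By \eqref{eq-max}, the half containing the negative end lies in $\{s\leq s_1\}$. These lower halves are embedded and disjoint. After truncating and perturbing them as in Lemma \ref{lem-chain}, we obtain $\Gamma'\geq x$. Since $x$ is isotopic to $\Gamma$, this proves (1).

Under the hypothesis of (2) or (3), there are no branches, by Lemma \ref{lem-branches} or Lemma \ref{lem-slice} respectively. Then $c_i$ is the whole slice of $u_i^k$. The upper halves lie in $\{s\geq s_1\}$ and give $x\geq\Gamma'$. By Proposition \ref{prop-ribbon}, $\Gamma'$ is isotopic to $x$, and hence to $\Gamma$. The period bound is \eqref{eq-period}.

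Now let $\lambda$ be arbitrary. Non-degenerate forms are $C^\infty$-dense in $\F(L)$ \cite[\S5.1]{Momin}. Choose such forms $\lambda_\nu\to\lambda$, and let $\Gamma'_\nu$ be the links found above. By \eqref{eq-period} and the Arzel\`a-Ascoli theorem, a subsequence converges smoothly to a collection $\Gamma'$ of closed orbits of $\lambda$ satisfying the period bound.

No limit orbit lies in $L$, since $a_i$ is not represented in $\partial M$. So the $i$th limit lies in the class $a_i$, and the limits are simple and distinct. Therefore $\Gamma'$ is isotopic to $\Gamma'_\nu$ for large $\nu$. This proves (1).

If $\Gamma'$ is not isotopic to $\Gamma$, then branches occur for all large $\nu$. By Lemma \ref{lem-branches} and \eqref{eq-period}, the forms $\lambda_\nu$ have index one orbits of bounded period. A subsequence converges to a closed orbit $z$ of $\lambda$. Since $\partial M$ is incompressible, $z$ does not lie in $L$. So $z$ is contractible in $V\setminus L$, and $\CZ_-(z)\leq1\leq\CZ_+(z)$. This proves (2).
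\end{proof}

\section{Examples}

\subsection{Fibered hyperbolic links}

We use the following standard properties of a pseudo-Anosov map $\psi$ of a punctured surface \cite{BK,Boyland}.
\begin{itemize}
\item A simple closed orbit of the suspension represents a primitive, non-peripheral class, and it is the only closed orbit in that class.
\item At a point of least period $m$, the fixed point index of $\psi^m$ is non-zero. It is $1-k$ if $\psi^m$ preserves each of the $k\geq2$ prongs at the point, and $1$ otherwise.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{cor-fibered}]
Hypothesis $(A)$ holds, since $M$ is the mapping torus of a surface of negative Euler characteristic. The link $\Gamma$ is proper by the first property above.

Being fibered is an open condition on $\lambda_0\in\F(L)$. Indeed, $|d\phi|=O(1/r)$ at distance $r$ from $L$, while the $D^2$-component of the change in the Reeb field is $C^1$-small and vanishes on $L$. So we may assume that $\lambda_0$ is non-degenerate. Its closed orbits in $V\setminus L$ have positive degree under $\pi$, so it is a model.

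Put $m_i=\deg(\pi|_{\gamma_i})$. An orbit in the class $a_i$ has period at most $m_i/\inf d\pi(X_{\lambda_0})$. Hence $\Gamma$ has finitely many realizations. We compute the sum of their signs by the continuation argument of \cite{AF,Hall}.

Let $F$ be the closed surface obtained by adding a marked point at each end of a fiber. The return map of $\lambda_0$ extends to a homeomorphism $f_0$ of $F$. Choose an isotopy $h_\tau$ that starts at the identity, fixes the marked points, and satisfies $f_0h_1=\psi$. Put $f_\tau=f_0h_\tau$. Regard $V\setminus L$ as the mapping torus of $f_0$, and join $p$ to $f_\tau(p)$ by the path $\theta\mapsto(h_{\theta\tau}(p),\theta)$. Periodic orbits of $f_\tau$ then become closed braids in $V\setminus L$.

Consider the fixed points of the maps
\[
G_\tau=f_\tau^{m_1}\times\dots\times f_\tau^{m_n}:F^n\to F^n .
\]
Let $\mathcal P$ be the set of pairs $(\tau,p)$ such that $G_\tau(p)=p$ and each $p_i$ is unmarked and traces a loop in the class $a_i$. Points near a marked point trace peripheral loops. So $\mathcal P$ is open and closed in the compact set of all fixed points.

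The classes $a_i$ are primitive and distinct, so each point of $\mathcal P$ traces an embedded link. Uniformly close braids are isotopic, so the isotopy class of this link is locally constant. The subset of $\mathcal P$ on which the link is isotopic to $\Gamma$ is therefore open and closed as well. By homotopy invariance, its fixed point index is the same at $\tau=0$ and at $\tau=1$:
\[
m_1\cdots m_n\sum_{x\in S}\epsilon(x)=m_1\cdots m_n\prod_i\mathrm{ind}(\psi^{m_i},\gamma_i)\neq0 .
\]
Here $S$ is the set of all realizations. So $\Gamma$ is essential for $\lambda_0$, and Theorem \ref{thm-main} gives all the assertions.
\end{proof}

\begin{remark}
The model need not have $\psi$ as its return map, and it may have many orbits in each class $a_i$. This is the purpose of the trace in Section 4. In particular there is no condition on the flux of $\psi$ or on its action on homology.
\end{remark}

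\subsection{The figure eight knot}

\begin{proof}[Proof of Corollary \ref{cor-eight}]
A transverse isotopy extends to a contact isotopy, so we may assume that $L$ is the binding. The monodromy is pseudo-Anosov. Ghrist \cite{Ghrist}, using the template of Birman and Williams \cite{BW}, proved that every link in $S^3$ is isotopic to a finite union of closed orbits of its suspension. Apply Corollary \ref{cor-fibered} to each such union.
\end{proof}

\subsection{Anosov Reeb flows}

\begin{proof}[Proof of Corollary \ref{cor-anosov}]
Take $L=\emptyset$. A closed $3$-manifold with an Anosov flow is covered by $\R^3$, and the closed orbits of the flow are hyperbolic and non-contractible. So $(A)$ holds and the Anosov contact form is a model.

For a closed orbit, $\det(I-P)$ is negative exactly when the stable line bundle is orientable along it. This depends only on the homotopy class of the orbit. So all realizations of $\Gamma$ have the same sign, and case (b) of Definition \ref{def-essential} holds. Now apply Theorem \ref{thm-main}.
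\end{proof}

\end{document}
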